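\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}

\begin{document}

\title[]{\sc Spectra of indicator functions and the Steinhaus problem
for arbitrary countable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier transform of a set of finite positive measure in
$\R^d$, $d\ge2$, cannot vanish on all rotations of a lattice with the origin
removed. The proof uses neither arithmetic nor periodicity. It also shows that
no countable set with more than one point has a measurable Steinhaus set.
\end{abstract}
\maketitle

\section{The result}

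Let $S\subset\R^d$ have finite positive Lebesgue measure $|S|$. The function
$$
\wh{1_S}(\xi)=\int_S e^{-2\pi i x\cdot\xi}\,dx
$$
is continuous, and one may ask on which sets it can vanish.

By the uncertainty principle of Benedicks and Amrein--Berthier \cite{Ben85},
\cite{AB77}, it cannot vanish outside a set of finite measure. Still, its zero
set may be very large. Kargaev \cite{Kar82} found $S\subset\R$ for which the
zero set contains an interval, and Nazarov and Olevskii \cite{NO17} found one
for which its complement has density zero.

An older instance of the question concerns a zero set of measure zero. In the
1950s Steinhaus asked whether a planar set can meet every congruent copy of
$\Z^2$ in exactly one point. Jackson and Mauldin \cite{JM02} constructed such a
set by transfinite induction. Given a finite or countable $\Lambda\subset\R^d$,
we call a measurable set $S$ a \emph{measurable Steinhaus set} for $\Lambda$ if
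it meets $g\Lambda$ in exactly one point for almost every rigid motion $g$. For
a lattice this means that $|S|$ equals its covolume and that $\wh{1_S}$
vanishes on all rotations of the dual lattice, except at the origin.

For $\Z^2$ such a set cannot be bounded \cite{Cro82}, \cite{Bec89}. Kolountzakis
and Wolff \cite{KW99} showed that its moments of order greater than $46/27$
must be infinite, and that there is no such set for $\Z^d$, $d\ge3$. The latter
result was reproved and extended to other lattices with integral quadratic forms
in \cite{KP02}, \cite{MY03}, \cite{CM07}, always for $d\ge3$. Finite planar
sets and $\Z\times\{0\}$ were treated in \cite{KP17}. The case of $\Z^2$ is
listed as open in \cite{Lai26}.

Here we treat all lattices, with no condition on the value of $|S|$.

\begin{theorem}\label{t1}
Let $d\ge2$, let $\Gamma\subset\R^d$ be a lattice of full rank, and let
$0<|S|<\infty$. Then $\wh{1_S}$ does not vanish identically on the union of the
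spheres $|\xi|=|\gamma|$, $\gamma\in\Gamma\setminus\{0\}$.
\end{theorem}

In fact, the lattice structure plays no role.

\begin{theorem}\label{t2}
Let $d\ge2$, let $\Lambda\subset\R^d$ be finite or countable, let
$S\subset\R^d$ be measurable, and let $M\ge1$ be an integer. Assume that either
$$
\text{\rm(a)}\ \ |S|<\infty,\qquad\text{or}\qquad
\text{\rm(b)}\ \ M=1\text{ and }\#\Lambda\ge2 .
$$
Then it is impossible that
\begin{equation}\label{tile}
\#\{\lambda\in\Lambda: g\lambda\in S\}=M
\quad\text{for almost every rigid motion }g.
\end{equation}
In particular, no finite or countable set with more than one point has a
measurable Steinhaus set.
\end{theorem}

Theorem \ref{t1} follows from case (a) with $\Lambda$ dual to $\Gamma$. Indeed,
if $\wh{1_S}$ vanished on the spheres, the periodization of $1_S$ over every
rotation of $\Lambda$ would equal its mean almost everywhere, and this mean
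would be a positive integer.

The proof is geometric. Equation \eqref{tile} forces huge spheres to pass
through thin cracks in $S$, and forces these cracks to be filled by other huge
spheres. We show that passing from a sphere to one that crosses it typically
leads to a narrower crack. This is incompatible with the symmetry of the
crossing relation.

The idea of extracting regularity from \eqref{tile} comes from \cite{KW99}. The
way we measure tangency, and the maximal estimate in Lemma \ref{lmax}, are
modelled on the work of Bourgain \cite{Bou86} and Wolff \cite{Wol97} on circles.
The only deep result used is the decoupling theorem of Bourgain and Demeter
\cite{BD15}.

\section{Proof}

\subsection{}
Suppose that \eqref{tile} holds. We write $B_r$ for the open ball of radius $r$
about the origin, $C(y,r)$ for the sphere with center $y$ and radius $r$, and
$\sigma_r$ for the uniform probability measure on $C(0,r)$. On spheres and
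hyperplanes, $dx$ and $|\cdot|$ denote surface measure. The group $SO(d)$
carries its Haar probability measure $d\rho$. The letters $K,c$ stand for
positive constants whose values may change. For $a\in\Lambda$ put
$$
g_{a,x,\rho}(z)=x+\rho(z-a)\qquad(x\in\R^d,\ \rho\in SO(d)).
$$
For each $a$, the measure $dx\,d\rho$ is Haar measure on the rigid motions.

Clearly $|S|>0$. Integrating \eqref{tile} over $x$ in a ball, with a typical
$\rho$ fixed, we see that the number of points of $\Lambda$ in a unit ball is
bounded.

Replace $S$ by the Borel set of its density points. Then the left side of
\eqref{tile} is at most $M$ for \emph{every} $g$. Indeed, $M+1$ density points
stay in $S$ under a set of small translations of positive measure. By
continuity of translation in $L^1_{\rm loc}$, this persists when $\rho$ is
slightly changed.

A \emph{particle} is a pair $p=(y,\lambda)\in S\times\Lambda$. It is
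\emph{present} at $g$ if $g\lambda=y$. Thus at most $M$ particles are present at
any $g$, and exactly $M$ at almost every $g$. For $a\in\Lambda$ and
$\lambda\ne a$ put
$$
C_a(p)=C(y,|\lambda-a|),\qquad d\nu_a(p)=\frac{dp}{|C_a(p)|},
$$
where $dp$ is the product of Lebesgue measure and counting measure. If $p$ is
present at $g_{a,x,\rho}$, then $C_a(p)$ passes through $x$, and the concentric
sphere $C_b(p)$ passes through $x+\rho(b-a)$.

The substitution $y=x+\rho(\lambda-a)$ gives, for Borel $F\ge0$,
\begin{equation}\label{basic}
\iint\sum_p F(x,p)\,dx\,d\rho=\int\!\!\int_{C_a(p)}F(x,p)\,dx\,d\nu_a(p),
\end{equation}
the sum being over the particles with $\lambda\ne a$ present at $g_{a,x,\rho}$.
Taking $F=1_{B_2}(x)$, we get
\begin{equation}\label{finite}
\nu_a\{p:\ |\lambda-a|\ge1,\ C_a(p)\cap B_1\ne\emptyset\}<\infty .
\end{equation}
We also need the following case of the coarea formula. For any sphere or
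hyperplane $C$,
\begin{multline}\label{coarea}
\int_C\int F(x,x+z)\,d\sigma_r(z)\,dx\\
=\frac1{|C(0,r)|}\int_{\R^d}\int_{C\cap C(y,r)}
\frac{F(x,y)}{\gamma}\,d\mathcal H^{d-2}(x)\,dy ,
\end{multline}
where $\gamma$ is the sine of the angle between $C$ and $C(y,r)$, and
$\mathcal H^{d-2}$ is Hausdorff measure.

\subsection{}
In both cases (a) and (b) the function $1_S$ is not constant. Hence it is not
in the Sobolev space $H^{1/2}_{\rm loc}$. For otherwise
$$
\int_{B_r}|1_S(x+z)-1_S(x)|\,dx=\int_{B_r}|1_S(x+z)-1_S(x)|^2\,dx=o(|z|)
$$
as $z\to0$, for every $r$, and the gradient of $1_S$ would vanish. Translate $S$
so that $1_S$ is not in $H^{1/2}$ in any neighborhood of the origin.

Let $n$ be a unit vector. A particle $(y,\lambda)$ is \emph{$\alpha$-close} to
$(a,x_0,\rho_0,n)$ if $|\lambda-a|>1/\alpha$ and it is present at some
$g_{a,x,\rho}$ such that $|x-x_0|<\alpha$, $\|\rho-\rho_0\|<\alpha$, and $y-x$
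makes an angle less than $\alpha$ with the line $\R n$.

\begin{lemma}\label{lexist}
For each $a\in\Lambda$ there is $n$ such that, for all $\rho_0$ and $\alpha>0$,
the particles $\alpha$-close to $(a,0,\rho_0,n)$ form a set of positive
measure.
\end{lemma}

\begin{proof}
Suppose that for a given $n$ this set is null for some $\rho_0$ and some
$\alpha<1$. Take a smooth probability density $\omega$ on $SO(d)$ supported in
$\{\|\rho-\rho_0\|<\alpha\}$, and any $\zeta\in C_c^\infty(B_\alpha)$. By
\eqref{tile}, almost everywhere
$$
\zeta(x)1_S(x)=M\zeta(x)-\sum_{\lambda\ne a}\zeta(x)
\int1_S(x+\rho(\lambda-a))\,\omega(\rho)\,d\rho .
$$
Each integral is the convolution of $1_S$ with a smooth measure on a sphere,
whose Fourier transform is $O(|\xi|^{-1/2})$. So the finitely many terms with
$|\lambda-a|\le1/\alpha$ belong to $H^{1/2}$.

The sum of the other terms is an integral, with respect to $\nu_a$, of measures
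on the spheres $C_a(p)$. Their densities are supported in $B_\alpha$ and are
smooth uniformly in $p$. For almost every $p$, the normal to $C_a(p)$ on the
support of the density makes an angle at least $\alpha$ with $\R n$. Integration
by parts and \eqref{finite} show that the Fourier transform of this sum decays
rapidly in the cone of aperture $\alpha/2$ about $\R n$.

Thus $|\xi|\,|\wh{\zeta1_S}(\xi)|^2$ is integrable over that cone. If this
happened for every $n$, finitely many cones would cover $\R^d$, and
$\zeta1_S$ would belong to $H^{1/2}$ for all $\zeta$ supported near the origin.
\end{proof}

\subsection{}
Next we choose the finitely many points of $\Lambda$ with which we shall work.

\begin{lemma}\label{lJ}
After a common dilation of $S$ and $\Lambda$, there are disjoint nonempty finite
sets $J_0,J_1\subset\Lambda$ and a number $\mu>0$ with the following property.
Let $a\in J_i$, and let $H$ be a hyperplane meeting $B_1$. Then the pairs
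$(x,\rho)\in H\times SO(d)$ for which $g_{a,x,\rho}$ sends $M$ points of
$J_{1-i}$ into $S_0:=S\cap B_{1/2}$ form a set of measure at least $\mu$.
\end{lemma}

\begin{proof}
By \eqref{coarea}, uniformly in $H$ and $S_0$,
\begin{equation}\label{asym}
\int_H1_{S_0}*\sigma_r=(c_d+o(1))\,\frac{|S_0|}r\qquad(r\to\infty),
\end{equation}
where $c_d$ is the ratio of the areas of the unit spheres in $\R^{d-1}$ and
$\R^d$. In case (b), let $J_0,J_1$ be two different one-point subsets of
$\Lambda$, and dilate so that they are far apart. By the choice of the origin
$|S_0|>0$, so \eqref{asym} proves the lemma.

In case (a), dilate so that $M|S_0|>(M-1)|S|$. Let $N\to\infty$, and let $f$ be
supported in $B_{3N}$ with $|\nabla f|\le K/N$. Fix a typical $\rho$, multiply
\eqref{tile} by $f(g^{-1}0)$, and integrate over the translations:
$$
M\int f=\int_S\sum_{\lambda}f(\lambda-\rho^{-1}y)\,dy .
$$
The sum is $O(N^d)$ and differs from its value at $y=0$ by $O(|y|N^{d-1})$. So,
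uniformly in $f$,
\begin{equation}\label{dens}
|S|\sum_\lambda f(\lambda)=M\int f+o(N^d).
\end{equation}

Let $J_0,J_1$ be the parts of $\Lambda$ in the balls of radius $N$ centered at
$(\pm2N,0,\dots,0)$. They are nonempty by \eqref{dens}. Let $a\in J_i$. Let $F$
be a fixed smooth bump with values in $[0,1]$, rescaled to the ball of radius
$N/2$ concentric with the ball of $J_{1-i}$. Put
$$
I=c_d\int\frac{F(z)}{|z-a|}\,dz\asymp N^{d-1},\qquad
m(g)=\#\{\lambda: g\lambda\in S_0\}\le M .
$$
If $g\lambda\in S_0$, then $|g^{-1}0-\lambda|<1$. Hence
$F(g^{-1}0)=F(\lambda)+O(1/N)$, and $F(g^{-1}0)=0$ unless
$\lambda\in J_{1-i}$. Now let $g=g_{a,x,\rho}$. By \eqref{asym} and
\eqref{dens},
$$
\int_H\int m(g)F(g^{-1}0)\,d\rho\,dx=\Bigl(\frac{M|S_0|}{|S|}+o(1)\Bigr)I .
$$
Since $g^{-1}0=a-\rho^{-1}x$, polar coordinates give
$$
\int_H\int F(g^{-1}0)\,d\rho\,dx=(1+o(1))I .
$$
Both relations are uniform in $a$ and $H$. For large $N$ the integral of
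$(m(g)-M+1)F(g^{-1}0)$ is therefore at least $cN^{d-1}$. This integrand is at
most $1$, and it is positive only on the set in question.
\end{proof}

Put $J=J_0\cup J_1$ and $L=10+\operatorname{diam}J$. Fix a constant $R_*$ that
is sufficiently large in terms of $d$ and $L$. From now on, constants may depend
on $d$, $M$ and $J$.

A large parameter $R$ will be chosen in \ref{end}. We call a particle
\emph{distant} if $|\lambda|>R$. We always assume that
$R\ge R_*+2+\max_{a\in J}|a|$. Then $\nu_a\le2\nu_b$ on distant particles for
all $a,b\in J$, and if such a sphere $C_a(p)$ meets $B_2$, its center lies
outside $B_{R_*}$.

\subsection{}
For $a\in J$, let $G_a(x)$ be the measure of the set of $\rho$ for which $M$
non-distant particles with $\lambda\ne a$ are present at $g_{a,x,\rho}$. Note
that $G_a=0$ on $S$. Let $K_0$ be the volume of a $(d-1)$-dimensional ball of
radius $L$, and put
$$
\beta=\frac{\mu}{4K_0},\qquad \mu'=\frac{\mu}{8\,\#J},\qquad
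X_a=\{x\in B_1\setminus S:\ G_a(x)<\beta\}.
$$
The sets $X_a$ are the cracks mentioned above.

\begin{lemma}\label{lcrack}
For every $R$ there is $\alpha>0$ with the following property. To each $a\in J$,
$x\in B_1$ and unit vector $n$ there corresponds a set $T(a,x,n)\subset SO(d)$
of measure at least $2\beta$ such that, if $\rho\in T(a,x,n)$ and $p$ is
$\alpha$-close to $(a,x,\rho,n)$, then $p$ is distant and
$$
|C_b(p)\cap X_b|\ge\mu'\quad\text{for some }b\in J\setminus\{a\}.
$$
\end{lemma}

\begin{proof}
Let $0\le f\le1$ be a Borel function. Separating the crossings with $\gamma<t$
and applying \eqref{coarea} to the others, we get
$$
\int_{C\cap B_1}f*\sigma_r\le Kt+K_r\,t^{-1}\int_{B_{r+1}}f\qquad(0<t<1)
$$
for all spheres and hyperplanes $C$. Now $G_b(x)$ is the mean over $\rho$ of a
Lipschitz function of the finite sum $\sum1_S(x+\rho(\lambda-b))$, taken over
$\lambda\ne b$, $|\lambda|\le R$. Approximating $1_S$ by continuous functions,
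we conclude that $G_b$ can be approximated by continuous functions in
$L^1(C\cap B_1)$, \emph{uniformly in $C$}. The same is then true of
$$
\varphi_b=\varphi\cdot\max(1-G_b/\beta,0),
$$
where $\varphi\in C_c(B_1)$ is fixed, $0\le\varphi\le1$, and $\varphi=1$ on
$B_{1/2}$.

Let $a\in J_i$, and put
$$
\Psi(g)=\max_{E\subset J_{1-i},\ \#E=M}\ \prod_{b\in E}\varphi_b(gb).
$$
Let $|x|\le2$, and let $C\ni x$ be a hyperplane or a sphere of radius at least
$R_*$, with a continuous unit normal $n_C$. Define
$$
\Phi(C,x,\rho)=\int_C\int\Psi(g_{a,z,\rho'\rho})\,d\rho'\,dz,
$$
where the inner integral is the uniform average over the rotations $\rho'$
taking $n_C(x)$ to $n_C(z)$. If $C$ is a sphere, the motion $g_{a,z,\rho'\rho}$
is $g_{a,x,\rho}$ followed by a uniformly distributed rotation about the center
of $C$. So the image of $b$ runs over a concentric sphere, with density at most
$2$ with respect to surface measure. If $C$ is a hyperplane, the same holds with
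a parallel hyperplane.

If the $\varphi_b$ were continuous, $\Phi$ would be continuous on the compact
space of triples $(C,x,\rho)$, parametrized by $x$, $\rho$, $n_C(x)$ and the
signed curvature of $C$. By the uniform approximation above, $\Phi$ is
continuous in our case too.

Let $H$ be the hyperplane through $x\in B_1$ orthogonal to $n$. Then
$\Phi(H,x,\rho)\le K_0$. Since $\varphi_b=1$ on $S_0$, Lemma \ref{lJ} gives
$\int\Phi(H,x,\rho)\,d\rho\ge\mu$. Therefore
$$
T(a,x,n):=\{\rho:\ \Phi(H,x,\rho)>\mu/2\}
$$
has measure at least $2\beta$.

Let $p$ be as in the lemma, and let $g_{a,x_1,\rho_1}$ be the motion from the
definition of closeness. If $\alpha$ is small, then $p$ is distant and,by uniform continuity, $\Phi(C_a(p),x_1,\rho_1)>\mu/4$. The particle $p$ is
present at every motion $g$ entering this integral. Hence at most $M-1$ of the
points $gb$, $b\in J_{1-i}$, lie in $S$, and so
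$\Psi(g)\le\sum_{b\in J_{1-i}}1_{X_b}(gb)$. Integration gives
$\mu/4\le2\sum_{b\in J_{1-i}}|C_b(p)\cap X_b|$.
\end{proof}

\subsection{}
Let $y\ne y'$ lie outside $B_{R_*}$. Call the line through them their
\emph{axis}. For $z\in B_{2L}$, let $s(z)$ be the distance from $z$ to the axis,
and let $\gamma(z)$ be the sine of the angle between $z-y$ and $z-y'$. Computing
the area of the triangle $zyy'$ in two ways, we get
\begin{equation}\label{area}
\tfrac12\kappa s(z)\le\gamma(z)\le2\kappa s(z),\qquad
\kappa:=\frac{|y-y'|}{|y|\,|y'|}\le\frac2{R_*}.
\end{equation}
If spheres $C,C'$ centered at $y,y'$ meet at $x\in B_1$, define the \emph{depth}
of their crossing by
$$
w(C,C')=\gamma(x)\min(s(x),1),
$$
and put $w(C,C)=0$. The depth is symmetric and does not depend on the choice of
$x$. By \eqref{area},
\begin{equation}\label{angle}
\gamma(x)^2\le w(C,C').
\end{equation}

Let $0\le h\le1$ vanish outside $B_2$, and let $\eps>0$. For a sphere $C$ put
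$$
A_uh(C)=\frac1u\int_{\dist(z,C)\le u}h(z)\,dz,\qquad
w_h(C)=\sup\{u>0:\ A_uh(C)\ge\eps\},
$$
with $\sup\emptyset=0$. We call $w_h(C)$ the \emph{width} of $C$. If it is
positive, the supremum is attained.

Let $h_a(x)$ be the mean over $\rho$ of the number of distant particles present
at $g_{a,x,\rho}$. We shall use the function
\begin{equation}\label{defh}
h=\frac1M\,1_{B_2}\max_{a\in J}h_a .
\end{equation}
By dominated convergence, $\int h\to0$ as $R\to\infty$.

An \emph{$a$-step} from a distant particle $p$ is a triple $(x,\rho,p')$ in
which $x\in C_a(p)\cap B_1$ and $p'$ is a distant particle present at
$g_{a,x,\rho}$. We measure steps by $dx\,d\rho$ times counting measure in $p'$.
The total measure is at most $K$. The depth of the step is
$$
w_a(p,p')=w(C_a(p),C_a(p')),
$$
and we also write $w_a(p)=w_h(C_a(p))$. Steps of depth zero form a null set,
because for fixed $x$ and $\lambda'$ the direction of $\rho(\lambda'-a)$ is
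uniformly distributed.

\begin{lemma}\label{ldeep}
For every distant $p$ and every $a\in J$, the $a$-steps from $p$ with
$w_a(p,p')>w_a(p)$ have measure at most $K\eps$.
\end{lemma}

\begin{proof}
Put $C=C_a(p)$. It suffices to show that the steps of depth at least $u$ have
measure at most $KA_uh(C)$, and then let $u$ decrease to $w_a(p)$. By
\eqref{coarea} and \eqref{basic}, this follows on integrating over $p'$ the
inequality
$$
\frac1\gamma\,\mathcal H^{d-2}(C\cap C'\cap B_1)\le
\frac Ku\,\bigl|\{z\in C'\cap B_2:\ \dist(z,C)\le u\}\bigr|,
$$
where $C'=C_a(p')$ and $w(C,C')\ge u$.

To prove it, start from each $x\in C\cap C'\cap B_1$ and move along a meridian
of $C'$, relative to the axis, through the length
$u/(8\gamma)\le\min(s(x),1)/8$. Along the way $s(x)/2\le s(z)\le2s(x)$, so
$\gamma(z)\le8\gamma$ by \eqref{area}. The function $|z-y|$ changes at a rate at
most $\gamma(z)$, so we stay within distance $u$ of $C$. These arcs are
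disjoint, and they sweep out an area of at least
$c(u/\gamma)\mathcal H^{d-2}(C\cap C'\cap B_1)$.
\end{proof}

\subsection{}
Put $q=2(d+1)/(d-1)$. We use the cone decoupling theorem
\cite[Theorem 1.2]{BD15} in the following form. Let $0<\delta\le1$, and let
$\theta$ run over a boundedly overlapping family of sectors in $\R^d$ of
aperture $\delta^{1/2}$. If $U_\theta\in L^q(\R^{d+1})$ has spectrum in
$$
\{(\xi,t):\ \xi\in\theta,\ \tfrac12\le|\xi|\le2,\ |t-|\xi||\le\delta\},
$$
then, for every $e>0$,
$$
\Bigl\|\sum_\theta U_\theta\Bigr\|_q\le
K_e\,\delta^{-e}\Bigl(\sum_\theta\|U_\theta\|_q^2\Bigr)^{1/2}.
$$

For a Schwartz function $\psi$, write $\psi_k(z)=2^{kd}\psi(2^kz)$. The next
lemma is Wolff's deduction of local smoothing from decoupling \cite{Wol00},
carried out on a short interval of radii. What matters is that the loss depends
only on $k-j$.

\begin{lemma}\label{ldec}
Let $\wh\psi$ be smooth and supported in $\{\frac12\le|\xi|\le2\}$. Let
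$k\ge j\ge0$, let $I\subset[1/(30L),1]$ be an interval of length at most
$2^{-j}$, and let $Z\subset B_1\times I$ be a $2^{-k}$-separated set. Then, for
$f$ supported in $B_1$,
$$
\sum_{(y,r)\in Z}|f*\psi_k*\sigma_r(y)|^q\le K\,2^k\,2^{(k-j)/8}\|f\|_q^q .
$$
\end{lemma}

\begin{proof}
For $|\xi|\asymp2^k$, the asymptotic expansion of Bessel functions represents
$\wh\sigma_r(\xi)$ as a finite linear combination of the terms
$e^{\pm2\pi ir|\xi|}(r|\xi|)^{-(d-1)/2-l}$, $l\ge0$, plus $O(2^{-3dk})$. The
remainder contributes $O(2^{-2dk}\|f\|_q)$ at each of the $O(2^{k(d+1)})$ points
of $Z$, which is acceptable. Since $q(d-1)/2=d+1$, it remains to estimate
$2^{-k(d+1)}\sum_Z|U|^q$, where
$$
U(y,r)=\zeta(r)\int e^{2\pi i(y\cdot\xi\pm r|\xi|)}\,b(2^{-k}\xi)\wh f(\xi)\,d\xi .
$$
Here $b$ is smooth and supported in $\{\frac12\le|\xi|\le2\}$, and $\zeta$ is a
Schwartz bump at scale $2^{-j}$ with $|\zeta|\ge1$ on $I$ and with spectrum in
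$[-2^j,2^j]$. The spectrum of $U$ lies in a ball of radius $K2^k$, so
$$
2^{-k(d+1)}\sum_Z|U|^q\le K\|U\|_q^q .
$$

Put $\delta=2^{j-k}$, and split $U=\sum U_\theta$ by a smooth partition of unity
into $O(\delta^{-(d-1)/2})$ sectors of aperture $\delta^{1/2}$. Decoupling,
after rescaling, and H\"older's inequality give
$$
\|U\|_q^q\le K\delta^{-1/8}\,\delta^{-1}\sum_\theta\|U_\theta\|_q^q .
$$
For fixed $r$, Plancherel's theorem gives
$$
\sum_\theta\|U_\theta(\cdot,r)\|_2^2\le K|\zeta(r)|^2\|f\|_2^2 .
$$
Each $\theta$ splits into $O(2^{j(d-1)/2})$ sectors of aperture $2^{-k/2}$. By
the usual integration by parts \cite{SSS91}, the convolution kernel of each of
these has $L^1$ norm at most $K(1+|r|)^K$. Hence
$$
\|U_\theta(\cdot,r)\|_\infty\le K|\zeta(r)|(1+|r|)^K2^{j(d-1)/2}\|f\|_\infty .
$$
Interpolating, with $(q-2)(d-1)/2=2$, and integrating in $r$, we get
$\sum_\theta\|U_\theta\|_q^q\le K2^{2j}2^{-j}\|f\|_q^q$. Finally,
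$\delta^{-1}2^j=2^k$.
\end{proof}

\subsection{}
We come to the main estimate.

\begin{lemma}\label{lmax}
Let $0<|v|\le L-1$ and $\eps,\eta>0$. There is $\tau>0$ with the following
property. Let $0\le h\le1$ vanish outside $B_2$, let $\int h\le\tau$, and let
$C$ be a sphere with center $y\notin B_{R_*}$. For $x\in C\cap B_1$,
$\rho\in SO(d)$ and $y'\notin B_{R_*}$, denote by $C'$ and $C''$ the spheres
centered at $y'$ that pass through $x$ and $x+\rho v$, respectively. Call the
triple $(x,\rho,y')$ \emph{bad} if
$$
0<w(C,C')\le w_h(C'').
$$
Then the pairs $(x,\rho)$ occurring in bad triples lie in a set of measure at
most $\eta$.
\end{lemma}

\begin{proof}
In this proof constants may also depend on $v,\eps,\eta$. We first choose a
large integer $m_0$, and then a small $\tau$.

\smallskip
(i) \emph{Reduction to nearly tangent spheres.}
Discard the pairs $(x,\rho)$ for which $\rho v$ makes an angle less than
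$\alpha_0$ with the line $\R(x-y)$. We choose $\alpha_0$ so that they have
measure at most $\eta/3$. On the remaining pairs, for each $x$, the number
$$
t=|x+\rho v-y|
$$
has a distribution with bounded density. Let $h^*$ be the Hardy--Littlewood
maximal function of $r\mapsto\int_{C(y,r)}h$. The latter function has integral
at most $\tau$. So the pairs with $h^*(t)>\sqrt\tau$ have measure at most
$K\sqrt\tau\le\eta/3$. Discard them too.

Consider a bad triple that remains. Put
$$
u=w_h(C'')\le\tau/\eps\le1,\qquad W=\kappa\max(s(x),1).
$$
By \eqref{area}, $\gamma(z)\le KW$ on $B_{2L}$. The gradient of $|z-y|$ along
$C''$ has length $\gamma(z)$, so
\begin{equation}\label{shell}
\bigl||z-y|-t\bigr|\le KW\qquad(z\in C''\cap B_{2L}).
\end{equation}
It follows that $\eps\le A_uh(C'')\le K(1+W/u)\sqrt\tau$. Thus $u/W$ is as small
as we please. On the other hand, \eqref{area} gives
$$
u\ge w(C,C')\ge\tfrac12W\min(s(x),1)^2 .
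$$
Hence $s(x)<1$ and $W=\kappa\le2/R_*$. Define integers $j,k$ by
$2^{-j-1}<W\le2^{-j}$ and $2^{-k-1}<u\le2^{-k}$. Then
\begin{equation}\label{tang}
k-j>m_0,\qquad s(x)\le2\cdot2^{-(k-j)/2}.
\end{equation}

\smallskip
(ii) \emph{Inversion.}
Put $z_*=10Ly/|y|$ and $\iota(z)=(z-z_*)/|z-z_*|^2$. On $B_{2L}$ this map is a
contraction with Lipschitz inverse. The axis meets $B_2$, so $y'$ is almost
parallel to $y$. As $R_*$ is large, $8L\le\dist(z_*,C'')\le12L$. Therefore
$$
\iota C''=C(\wt y,\wt r)\subset B_{1/2},\qquad 1/(30L)\le\wt r\le1 .
$$

Let $I$ be the dyadic interval of length $2^{-j}$ containing $t$, and let $t_0$
be its left end. By \eqref{shell}, a cap of fixed size on $\iota C''$ lies
within $K2^{-j}$ of the sphere $\iota C(y,t_0)$. The difference of the equations
of these two spheres is an affine function that is $O(2^{-j})$ on the cap, so
its coefficients are $O(2^{-j})$. Thus \emph{$\wt r$ lies in an interval of
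length $K2^{-j}$ determined by $I$}.

Put $\wt h=h\circ\iota^{-1}$ and
$$
\Sigma_I=\iota\{z\in B_3:\ \dist(|z-y|,I)\le K2^{-j}\}.
$$
By \eqref{shell}, with a suitable $K$ this set contains all points of
$\iota B_3$ within distance $2^{1-j}$ of $\iota C''$. For fixed $j$ the sets
$\Sigma_I$ have bounded overlap. Since $h^*(t)\le\sqrt\tau$,
\begin{equation}\label{mass}
\int_{\Sigma_I}\wt h\le K2^{-j}\sqrt\tau .
\end{equation}

\smallskip
(iii) \emph{Selection of a frequency.}
Take Schwartz functions $\phi$ and $\chi$ such that $\phi\ge0$, $\phi\ge1$ on
$B_2$, $\wh\phi$ is supported in $B_1$, $\wh\chi=1$ on $B_1$, and $\wh\chi$ is
supported in $B_2$. Put $\psi=\chi-\chi_{-1}$, so that
$\psi_l=\chi_l-\chi_{l-1}$.

The inequality $A_uh(C'')\ge\eps$ implies
$\wt h*\phi_k*\sigma_{\wt r}(\wt y)\ge c$. We have $\phi_k=\phi_k*\chi_k$, and
$\wt h*\chi_k*\sigma_{\wt r}$ is bounded by a constant. Hence there is a point
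$y^\circ$ with
$$
|y^\circ-\wt y|\le K2^{-k}\le2^{-j},\qquad
|\wt h*\chi_k*\sigma_{\wt r}(y^\circ)|\ge c .
$$

For $m\ge0$, the kernels $\chi_{j+m}*\sigma_{\wt r}$ and
$\psi_{j+m}*\sigma_{\wt r}$ are $O(2^{j+m})$. Their $L^1$ norms outside the
$2^{-j}$-neighborhood of $C(0,\wt r)$ are $O(2^{-m})$. So \eqref{mass} gives
$$
|\wt h*\chi_{j+m_0}*\sigma_{\wt r}(y^\circ)|\le
K2^{m_0}\sqrt\tau+K2^{-m_0}\le c/2 .
$$
Now $\chi_k=\chi_{j+m_0}+\sum_{m_0<m\le k-j}\psi_{j+m}$, and $m_0$ is large.
Therefore, for some $m$ with $m_0<m\le k-j$,
$$
|\wt h*\psi_{j+m}*\sigma_{\wt r}(y^\circ)|\ge2\cdot2^{-m/(8q)} .
$$
Put $f^{(l)}=\wt h*(\chi_{l+1}-\chi_{l-2})$. Then
$f^{(l)}*\psi_l=\wt h*\psi_l$. Also $|f^{(l)}|\le K$ everywhere, and
$|f^{(l)}|\le K2^{-l}$ outside $\iota B_3$. Hence restricting $f^{(j+m)}$ to
$\Sigma_I$ causes an error $O(2^{-m})$, and
\begin{equation}\label{large}
\bigl|(f^{(j+m)}1_{\Sigma_I})*\psi_{j+m}*\sigma_{\wt r}(y^\circ)\bigr|
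\ge2^{-m/(8q)} .
\end{equation}

\smallskip
(iv) \emph{Covering.}
Fix $j$, $m$ and $I$, and consider the bad triples with these parameters. Apply
Lemma \ref{ldec} to a maximal $2^{-j-m}$-separated set of their points
$(y^\circ,\wt r)$. By \eqref{large}, all their points $(\wt y,\wt r)$ are covered
by at most
\begin{equation}\label{count}
K\,2^{j+m}\,2^{m/4}\,\|f^{(j+m)}1_{\Sigma_I}\|_q^q
\end{equation}
balls of radius $K2^{-j-m}$.

We claim that the pairs $(x,\rho)$ corresponding to one such ball lie in a set
of measure at most $K2^{-m/2}2^{-j-m}$. Fix one triple corresponding to the
ball, and mark its data by the subscript $1$. Let $(x,\rho,y')$ be any other.
The equation of $C''$ is
$$
Q(z):=1-2\wt y\cdot(z-z_*)+(|\wt y|^2-\wt r^{\,2})|z-z_*|^2=0 .
$$
On $B_{2L}$ the vector $\nabla Q(z)$ is parallel to $z-y'$ and has length
comparable to $1$; on $C''$ its length is $2\wt r$. The coefficients of $Q-Q_1$
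are $O(2^{-j-m})$. By \eqref{area} and \eqref{tang}, it follows that
$$
\gamma_1(x)\le\gamma(x)+K2^{-j-m}\le K2^{-j}2^{-m/2},
$$
and so $s_1(x)\le K2^{-m/2}$. Thus $x$ lies near a fixed line through the center
of $C$, in a part of $C\cap B_1$ of area at most
$K2^{-m(d-1)/2}\le K2^{-m/2}$.

Further, $Q(x+\rho v)=0$, so $x+\rho v$ is within $K2^{-j-m}$ of $C_1''$. As
$\gamma_1(x)$ is small, $\rho v$ makes an angle at least $\alpha_0/2$ with
$\R(x-y_1')$. For fixed $x$, these two conditions confine $\rho$ to a set of
measure at most $K2^{-j-m}$. The claim is proved.

Multiply this bound by \eqref{count}, and sum over $I$, $j$ and $m$. By
Plancherel's theorem, the result is at most
$$
K\sum_{m>m_0}2^{-m/4}\sum_l\|f^{(l)}\|_q^q\le K\sum_l\|f^{(l)}\|_2^2
\le K\|\wt h\|_2^2\le K\tau .
$$
This is less than $\eta/3$ if $\tau$ is small.
\end{proof}

\subsection{}\label{end}
Now let $h$ be given by \eqref{defh}. Call an $a$-step from $p$ to $p'$
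\emph{regular} if
\begin{equation}\label{reg}
w_b(p')<w_a(p,p')\le w_a(p)\qquad\text{for all }b\in J\setminus\{a\}.
\end{equation}
Let $\vartheta>0$ be small in terms of $d$, $M$, $J$ and $\mu$. Choose $\eps$ by
Lemma \ref{ldeep}. Next choose $\tau$ by Lemma \ref{lmax}, applied to all
$v=b-a$ with distinct $a,b\in J$. Then choose $R$ so that $\int h\le\tau$. In
this way we ensure that
\begin{equation}\label{irr}
\text{the irregular $a$-steps from $p$ have measure at most }\vartheta,
\end{equation}
for every distant $p$ and every $a\in J$. We may take $\tau$ as small as we
like.

Let $\alpha$ be given by Lemma \ref{lcrack}. There are finitely many
$\lambda'\in\Lambda$ with $|\lambda'-a|\le1/\alpha$. By \eqref{angle}, for each
of them the $a$-steps from $p$ of depth less than $\delta$ to particles
$(y',\lambda')$ have measure $O(\sqrt\delta)$. Fix $0<\delta<1$ so small that
the total measure of these steps is at most $\vartheta$, and
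$\arcsin\sqrt\delta<\alpha$. Put
\begin{align*}
P_a&=\{p\text{ distant}:\ |C_a(p)\cap X_a|\ge\mu',\ w_a(p)<\delta\},\\
P_a'&=\{p\in P_a:\ w_b(p)\ge w_a(p)\text{ for some }b\in J\setminus\{a\}\},
\end{align*}
and
$$
V=\sum_{a\in J}\nu_a(P_a),\qquad V'=\sum_{a\in J}\nu_a(P_a').
$$
These numbers are finite by \eqref{finite}.

We first check that $V>0$. Fix $a\in J$, and take $n$ from Lemma \ref{lexist}.
Let $h^*$ now be the maximal function of $t\mapsto\int_{z\cdot n=t}h$. It
exceeds $\sqrt\tau$ on a set of measure at most $K\sqrt\tau$. For $b\ne a$, the
number $t_b=n\cdot\rho(b-a)$ has a fixed absolutely continuous distribution. So,
if $\tau$ is small in terms of $\beta$ and $J$, there is $\rho\in T(a,0,n)$ with
$h^*(t_b)\le\sqrt\tau$ for all $b\in J\setminus\{a\}$.

Let $p$ be $\alpha'$-close to $(a,0,\rho,n)$, with $\alpha'\le\alpha$ so small
that each $C_b(p)\cap B_3$ lies within $\delta$ of the hyperplane
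$z\cdot n=t_b$. Then $A_uh(C_b(p))\le4\sqrt\tau<\eps$ for all $u\ge\delta$, that
is, $w_b(p)<\delta$. By Lemma \ref{lcrack}, $p\in P_b$ for some $b$. By Lemma
\ref{lexist}, such particles form a set of positive measure. Thus $V>0$.

\subsection{}
It remains to show that $V=0$. By \eqref{basic}, for almost every $p\in P_a$
exactly $M$ particles are present at $g_{a,x,\rho}$ for almost all
$x\in C_a(p)$ and $\rho$. Take such a $p$ and a typical $x\in C_a(p)\cap X_a$.
Since $x\notin S$ and $G_a(x)<\beta$, a distant particle is present at
$g_{a,x,\rho}$ for all $\rho$ outside a set of measure $\beta$. Let $n(x)$ be
the outer normal to $C_a(p)$. It follows that the $a$-steps from $p$ with
$\rho\in T(a,x,n(x))$ have measure at least $\beta\mu'$.

Remove the irregular steps. The others have depth at most $w_a(p)<\delta$.
Remove also those with $|\lambda'-a|\le1/\alpha$. For each remaining step, $p'$
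is $\alpha$-close to $(a,x,\rho,n(x))$ by \eqref{angle}, and $w_b(p')<\delta$
for all $b\ne a$ by \eqref{reg}. Lemma \ref{lcrack} shows that $p'\in P_b$ for
some $b\ne a$. So, if $\vartheta\le\beta\mu'/4$, then for almost every
$p\in P_a$
\begin{equation}\label{many}
\text{the regular $a$-steps from $p$ to }\bigcup_{b\ne a}P_b
\text{ have measure at least }c_0,
\end{equation}
where $c_0=\beta\mu'/2$.

Integrate the measure on $a$-steps with respect to $d\nu_a(p)$. By
\eqref{basic}, we get the following measure on pairs $(p,p')$: take
$(x,\rho_1,\rho_2)\in B_1\times SO(d)\times SO(d)$ with the product measure, and
count the pairs of distant particles present at $g_{a,x,\rho_1}$ and
$g_{a,x,\rho_2}$, respectively. \emph{This measure is symmetric in $p$ and
$p'$.} So the steps in \eqref{many} may be counted from their ends.

If $p\in P_a'$ and the step from $p$ to $p'$ is regular, then
$$
w_a(p,p')\le w_a(p)\le w_b(p)\quad\text{for some }b\ne a .
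$$
Hence the reverse step, from $p'$ to $p$, is irregular. By \eqref{irr} and
\eqref{many},
$$
c_0V'\le K\vartheta V .
$$
If $p\in P_a$, $p'\in P_b$ with $b\ne a$, and both the step and its reverse are
regular, then
$$
w_b(p')<w_a(p,p')\le w_a(p'),
$$
so $p'\in P_b'$. Thus every step in \eqref{many} either has an irregular reverse
or ends in some $P_b'$. Consequently
$$
c_0V\le K\vartheta V+KV' .
$$
The constants $c_0$ and $K$ here depend only on $d$, $M$, $J$ and $\mu$. For
small $\vartheta$ the two inequalities give $V\le V/2$. This contradicts
$0<V<\infty$, and Theorem \ref{t2} is proved.

\begin{remark}
Theorem \ref{t1} fails for $d=1$, as an interval shows. It also fails for
general functions with values in $[0,1]$, which may have their spectrum in a
small ball. Our proof does not decide whether it holds for every nonzero
integrable function with support of finite measure. Nor does it cover equation
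\eqref{tile} when $M\ge2$ and $|S|=\infty$.
\end{remark}

\begin{thebibliography}{SSS91}

\bibitem[AB77]{AB77} W.~O.~Amrein, A.~M.~Berthier,
\emph{On support properties of $L^p$-functions and their Fourier transforms},
J. Funct. Anal. 24 (1977), 258--267.

\bibitem[Bec89]{Bec89} J.~Beck,
\emph{On a lattice-point problem of H.~Steinhaus},
Studia Sci. Math. Hungar. 24 (1989), 263--268.

\bibitem[Ben85]{Ben85} M.~Benedicks,
\emph{On Fourier transforms of functions supported on sets of finite Lebesgue
measure}, J. Math. Anal. Appl. 106 (1985), 180--183.

\bibitem[Bou86]{Bou86} J.~Bourgain,
\emph{Averages in the plane over convex curves and maximal operators},
J. Analyse Math. 47 (1986), 69--85.

\bibitem[BD15]{BD15} J.~Bourgain, C.~Demeter,
\emph{The proof of the $l^2$ decoupling conjecture},
Ann. of Math. 182 (2015), 351--389.

\bibitem[CM07]{CM07} W.~K.~Chan, R.~D.~Mauldin,
\emph{Steinhaus tiling problem and integral quadratic forms},
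Proc. Amer. Math. Soc. 135 (2007), 337--342.

\bibitem[Cro82]{Cro82} H.~T.~Croft,
\emph{Three lattice-point problems of Steinhaus},
Quart. J. Math. Oxford 33 (1982), 71--83.

\bibitem[JM02]{JM02} S.~Jackson, R.~D.~Mauldin,
\emph{On a lattice problem of H.~Steinhaus},
J. Amer. Math. Soc. 15 (2002), 817--856.

\bibitem[Kar82]{Kar82} P.~P.~Kargaev,
\emph{The Fourier transform of the characteristic function of a set, vanishing
on an interval}, Mat. Sb. 117 (1982), 397--411.

\bibitem[KP02]{KP02} M.~N.~Kolountzakis, M.~Papadimitrakis,
\emph{The Steinhaus tiling problem and the range of certain quadratic forms},
Illinois J. Math. 46 (2002), 947--951.

\bibitem[KP17]{KP17} M.~N.~Kolountzakis, M.~Papadimitrakis,
\emph{Measurable Steinhaus sets do not exist for finite sets or the integers in
the plane}, Bull. London Math. Soc. 49 (2017), 798--805.

\bibitem[KW99]{KW99} M.~N.~Kolountzakis, T.~Wolff,
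\emph{On the Steinhaus tiling problem}, Mathematika 46 (1999), 253--280.

\bibitem[Lai26]{Lai26} K.~Lai,
\emph{Common tiling functions with small support}, arXiv:2608.24879.

\bibitem[MY03]{MY03} R.~D.~Mauldin, A.~Q.~Yingst,
\emph{Comments about the Steinhaus tiling problem},
Proc. Amer. Math. Soc. 131 (2003), 2071--2079.

\bibitem[NO17]{NO17} F.~Nazarov, A.~Olevskii,
\emph{A function with support of finite measure and ``small'' spectrum},
arXiv:1701.09114.

\bibitem[SSS91]{SSS91} A.~Seeger, C.~D.~Sogge, E.~M.~Stein,
\emph{Regularity properties of Fourier integral operators},
Ann. of Math. 134 (1991), 231--251.

\bibitem[Wol97]{Wol97} T.~Wolff,
\emph{A Kakeya-type problem for circles},
Amer. J. Math. 119 (1997), 985--1026.

\bibitem[Wol00]{Wol00} T.~Wolff,
\emph{Local smoothing type estimates on $L^p$ for large $p$},
Geom. Funct. Anal. 10 (2000), 1237--1288.

\end{thebibliography}

\end{document}
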